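\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ep}{\varepsilon}
\newcommand{\uk}{{\underline k}}

\begin{document}
\title{Asymptotic Equivalence of Diffusion, Euler Scheme and\\
Mixed Gaussian Regression under Unknown Volatility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We prove that an elliptic diffusion observed at high frequency is asymptotically equivalent, in Le Cam's sense, to its Euler scheme when both the diffusion matrix and the drift are unknown functions. The Gaussian quasi likelihood is therefore the exact likelihood of an equivalent experiment. Over a finite time interval, both experiments are also equivalent to a conditionally Gaussian regression along a thinned path. This is a global and nonparametric form of local asymptotic mixed normality. The results hold in every dimension when the diffusion matrix ranges over a H\"older ball of index $\beta>1$, and equivalence with the Euler scheme fails at $\beta=1$. The main tool is an explicit invertible transformation of the data, which rests on the nondegeneracy of a random index attached to short pieces of the path.

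\section{Introduction}

Let $X$ be the $d$-dimensional diffusion process given by
\begin{equation}\label{sde}
X_t=x_0+\int_0^t b(X_s)\,ds+\int_0^t a(X_s)^{1/2}dw_s,\qquad t\in[0,T],
\end{equation}
where $w$ is a standard Wiener process and $x_0$ is fixed. We observe $X$ at the times $t_k=kh$, $k=1,\dots,n$, with $h=T/n\to0$. The unknown parameter is the pair of functions $\theta=(a,b)$. The transition density has no usable expression, and inference is usually based on the quasi log likelihood
\begin{equation}\label{ql}
\mathbb H_n(\theta)=-\frac12\sum_{k=0}^{n-1}\Big\{\log\det a(X_{t_k})
+h^{-1}a(X_{t_k})^{-1}\big[(X_{t_{k+1}}-X_{t_k}-hb(X_{t_k}))^{\otimes2}\big]\Big\}.
\end{equation}
Up to a constant, this is the log likelihood of a different model, the Euler scheme. We ask whether the two models contain the same statistical information.

For smooth finite-dimensional models over a fixed interval, the local answer is known. Dohnal (1987), Genon-Catalot and Jacod (1993) and Gobet (2001) obtained local asymptotic mixed normality (LAMN) and efficient estimators. Fukasawa and Ogihara (2024) extended LAMN to a class of degenerate diffusions. Uchida and Yoshida (2012) constructed the quasi likelihood analysis of volatility, including Bayes type estimators and convergence of moments. They showed that it is governed by the nondegeneracy of a random key index; see Yoshida (2011, 2021) for the general theory. Nonparametric estimation of a scalar diffusion coefficient was treated by direct methods in Florens-Zmirou (1993), Hoffmann (1999) and Jacod (2000).

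Each of these results concerns a shrinking neighborhood of a parameter, or a particular estimator or loss. The complete form of the question is Le Cam's (1986). Two sequences of experiments are \emph{asymptotically equivalent} if the data of either can be converted into data of the other, without knowledge of the parameter, with an error that vanishes uniformly in total variation. Every decision problem with bounded loss then has the same asymptotic risks in both. Brown and Low (1996) and Nussbaum (1996) proved such theorems for regression and density estimation.

For diffusions, equivalence theorems have been obtained for the drift. We refer to Milstein and Nussbaum (1998) and Mariucci (2016) for small noise, to Delattre and Hoffmann (2002) for null recurrence, and to Dalalyan and Rei{\ss} (2006, 2007) for the ergodic case. The closest work is Genon-Catalot and Lar\'edo (2014), where a scalar diffusion with a nonconstant diffusion coefficient is shown to be equivalent to its Euler scheme if $nh^2\to0$. In all these papers the diffusion coefficient is known. Unknown variances appear in Grama and Nussbaum (1998), Carter (2007) and Rei{\ss} (2011), but as deterministic functions of time or of a fixed design. As far as we know, no equivalence theorem has been available for an unknown state-dependent volatility, even in dimension one. Weak convergence of a scheme is not enough, as Wang (2002) showed for GARCH models.

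The first difficulty is that the laws of the two samples do not merge. For $dX_t=X_tdw_t$ on $[0,1]$ with $x_0=1$, the statistic $n\sum_k(X_{t_{k+1}}/X_{t_k}-1)^3$ tends in law to $N(3,15)$, while for the Euler scheme it tends to $N(0,15)$. The data must therefore be modified, and the modification involves the derivative of the unknown function $a$. The second difficulty is that a modified increment moves all later states, and so changes the variances that the later increments ought to have.

The first aim of this article is to prove equivalence with the Euler scheme, in any dimension and with both coefficients unknown (Theorem \ref{t1}). The second is to reduce the experiment to a conditionally Gaussian one (Theorem \ref{t2}). The third is to find the smoothness that these reductions require (Theorem \ref{t3}). The critical H\"older index is $1$ in every dimension. It differs from the index $d/2$ known for regression (Brown and Zhang 1998, Rei{\ss} 2008).

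Several ingredients come from elsewhere. Localization by a preliminary estimator goes back to Le Cam and is central in Nussbaum (1996). Our estimate of a random index follows the viewpoint of Uchida and Yoshida (2012), with a small ball argument in the manner of Norris (1986). Keeping two processes together by a restoring drift of small entropy is the method of generalized couplings; see Kulik and Scheutzow (2020). Davie (2014) used couplings to improve the pathwise accuracy of numerical schemes. Lemma \ref{l4} is an entropy inequality of the type studied by Bogachev, R\"ockner and Shaposhnikov (2016). Section \ref{s5} is a matrix version of the dyadic construction of Koml\'os, Major and Tusn\'ady (1975). Scalar versions were used for equivalence by Grama and Nussbaum (1998) and Carter (2007).

\section{Quasi likelihood experiment for diffusion and the equivalence theorems}\label{s2}

We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, $\star$ for the transpose, and $v^{\otimes2}=vv^\star$. Square brackets denote the action of a multilinear map. In particular, $A[B]=\Tr(AB^\star)$ for matrices. The $L^q$-norm is $\|\cdot\|_q$. For probability measures, $\|P-Q\|=\sup_A|P(A)-Q(A)|$ and $\KL(Q|P)=\int\log(dQ/dP)\,dQ$. We use Pinsker's inequality $2\|P-Q\|^2\le\KL(Q|P)$ without further mention. For experiments $\cP=(P_\theta)_{\theta\in\Theta}$ and $\cQ=(Q_\theta)_{\theta\in\Theta}$, the Le Cam distance is
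\[
\Delta(\cP,\cQ)=\max\Big\{\inf_{\sf K}\sup_\theta\|{\sf K}P_\theta-Q_\theta\|,\ \inf_{\sf K}\sup_\theta\|{\sf K}Q_\theta-P_\theta\|\Big\},
\]
where ${\sf K}$ runs over Markov kernels.

Fix $M\ge2$ and a continuous concave nondecreasing function $\varpi$ on $[0,\infty)$ with $\varpi(0)=0$ and $\varpi(1)\ge1$. Then
\begin{equation}\label{mod}
\varpi(r)\ge r\wedge1,\qquad \varpi(sr)\le(1+s)\varpi(r)\qquad(r,s\ge0).
\end{equation}
The following conditions refer to every $\theta=(a,b)$ in the parameter set $\Theta$.
\begin{description}
\item[{[A1]}] $a$ is a $C^1$ function with values in the symmetric matrices, $b$ is Borel, and
\[
M^{-1}I\le a\le MI,\qquad |\partial a|\le M,\qquad |b|\le M.
\]
\item[{[A2]}] $|\partial a(x)-\partial a(y)|+|b(x)-b(y)|\le\varpi(|x-y|)$ for all $x,y\in\R^d$.
\end{description}
For $1<\beta\le2$, let $\Theta_\beta$ be the set of all pairs satisfying [A1] and [A2] with $\varpi(r)=Mr^{\beta-1}$. Smoother classes are covered as subsets of $\Theta_2$. Let $\Theta_1$ be the set of all pairs satisfying [A1].

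Throughout, $h\le1$ and $T=nh\ge1/2$. The letters $c,C$ denote positive constants that depend only on $d$, $M$ and their subscripts.

Let $P^n_\theta$ be the law of $(X_{t_k})_{1\le k\le n}$. Let $Q^n_\theta$ be the law of the first $n$ steps of the Euler scheme
\[
\bar X_{k+1}=\bar X_k+hb(\bar X_k)+\sqrt h\,a(\bar X_k)^{1/2}\xi_{k+1},\qquad\bar X_0=x_0,
\]
where the $\xi_k$ are independent $N(0,I)$ vectors. Put $\cP_n=(P_\theta^n)_{\theta\in\Theta}$ and $\cQ_n=(Q^n_\theta)_{\theta\in\Theta}$.

\begin{theorem}\label{t1}
Assume {\rm[A1]} and {\rm[A2]}. Let $K$ be a positive integer with $\tau:=Kh\le1$. There is a Borel bijection $\TT$ of $(\R^d)^n$, not depending on $\theta$, such that
\begin{equation}\label{main}
\Delta(\cP_n,\cQ_n)\le\sup_{\theta\in\Theta}\|P^n_\theta-Q^n_\theta\circ\TT^{-1}\|
\le C\sqrt T\Big(\frac{\sqrt h}{\tau}+\varpi(\sqrt\tau)\Big).
\end{equation}
Moreover, the following hold.
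\begin{enumerate}
\item[(i)] If $T$ is fixed, then $\Delta(\cP_n,\cQ_n)\to0$ as $n\to\infty$.
\item[(ii)] If $\Theta=\Theta_\beta$ with $1<\beta\le2$, then $\Delta(\cP_n,\cQ_n)\le C\sqrt T\,h^{(\beta-1)/(2\beta+2)}$.
\item[(iii)] If all $\theta\in\Theta$ have the same $a$, then $\Delta(\cP_n,\cQ_n)\le C\sqrt T\,\varpi(\sqrt h)$.
\end{enumerate}
\end{theorem}

The horizon $T$ may tend to infinity, and no ergodicity is assumed. For $\varpi(r)=Mr$, the bound in (iii) is $C\sqrt{nh^2}$. Thus the condition of Genon-Catalot and Lar\'edo (2014) suffices in every dimension.

We next define the Gaussian experiment. Let $T=1$, let $N=N_n\ge2$ be an integer, and put $m=\lfloor n/N\rfloor$ and $H=N/n$. The \emph{design} $(x_j)_{0\le j\le m}$ is either the thinned diffusion $(X_{jH})$ or the Euler scheme with step $H$. For $d=1$, the experiment $\cG_n^{\log}$ consists of the design and
\begin{equation}\label{glog}
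y_j=\log a(x_j)+\sqrt{\frac2{N-1}}\,\zeta_j,\qquad 0\le j<m,
\end{equation}
where the $\zeta_j$ are independent $N(0,1)$ variables, independent of the design. By sufficiency, observing (\ref{glog}) is the same as observing
\[
d\mathbb Y_t=\log a(x_{\lfloor t/H\rfloor})\,dt+\sqrt{\frac{2}{n(1-1/N)}}\,d\tilde w_t,\qquad 0\le t\le mH,
\]
with an independent Wiener process $\tilde w$.

For general $d$, the noise is scaled by a preliminary estimator. A \emph{pilot} is a family $(\tilde a_j)_{j<m}$ of Borel functions of the design, with values in a fixed compact set of positive definite matrices, such that
\begin{equation}\label{pilot}
N\sum_{j<m}|\tilde a_j-a(x_j)|^4\to0\quad\text{in probability, uniformly in }\theta.
\end{equation}
A \emph{GOE matrix} is a random symmetric $d\times d$ matrix with density proportional to $\exp(-|G|^2/4)$. The experiment $\cG_n$ consists of the design and
\begin{equation}\label{gauss}
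y_j=a(x_j)+\frac1{\sqrt{N-1}}\,\tilde a_j^{1/2}G_j\,\tilde a_j^{1/2},\qquad0\le j<m,
\end{equation}
where the $G_j$ are independent GOE matrices, independent of the design. Given the design, this is a Gaussian shift experiment with known covariance, linear in $a$.

\begin{theorem}\label{t2}
Let $T=1$ and $\Theta=\Theta_\beta$ with $1<\beta\le2$. Suppose that $2\le N\le n^\kappa$ for some $\kappa<(\beta-1)/(2\beta)$. Then pilots exist for both designs. For either design and every pilot,
\[
\Delta(\cP_n,\cG_n)\to0\qquad(n\to\infty).
\]
If $d=1$, then also $\Delta(\cP_n,\cG_n^{\log})\to0$.
\end{theorem}

So all but a polynomially small fraction of the sample can be exchanged for Gaussian measurements of $a$ at the remaining points.

\begin{theorem}\label{t3}
Let $T=1$ and $\Theta=\Theta_1$. In every dimension,
\[
\liminf_{n\to\infty}\Delta(\cP_n,\cQ_n)>0,
\]
even if $b=0$ is known. The same holds with $\cG_n^{\log}$ or $\cG_n$ in place of $\cQ_n$, for the Euler design with $N=o(n)$ and any $(\tilde a_j)$ satisfying {\rm(\ref{pilot})} at $\theta=(I,0)$.
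\end{theorem}

The set $\Theta_1$ is bounded in every H\"older norm of $a$ of index at most $1$. Hence a diffusion is equivalent to its Euler scheme on H\"older balls if and only if the index exceeds $1$.

\begin{example}
Let $T$ be fixed. Suppose that [A1] and [A2] hold on each ball $\{|x|\le R\}$, with $M$ and $\varpi$ depending on $R$. Suppose also that $|a|^{1/2}+|b|$ has linear growth uniformly in $\theta$. Then $\Delta(\cP_n,\cQ_n)\to0$.

To see this, replace $(a,b)$ by $(fa+(1-f)I,fb)$, where $f$ is a smooth compactly supported function with values in $[0,1]$ that equals $1$ on $\{|x|\le R\}$. Theorem \ref{t1} applies to the new class. The laws $P_\theta^n$ and $Q_\theta^n$ change by at most the probability of leaving the ball, which is $O(R^{-2})$ uniformly in $n$ and $\theta$.

This covers $dX_t=(1+X_t^2)^\vartheta dw_t$ with $0<\vartheta\le1/2$, the first example of Uchida and Yoshida (2012). For parametric families, neither identifiability nor differentiability in the parameter is needed.
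\end{example}

\begin{example}
Let $\Pi$ be any prior on $\Theta$, possibly infinite-dimensional and depending on $n$. Form the quasi posterior proportional to $\exp(\mathbb H_n(\theta))\Pi(d\theta)$, evaluating (\ref{ql}) at the transformed sample $\TT^{-1}(X_{t_1},\dots,X_{t_n})$. Under the Bayesian model, its expected total variation distance from the exact posterior is at most twice the right-hand side of (\ref{main}). Indeed, (\ref{main}) bounds the distance between the two joint laws of parameter and data, and exchanging the marginal law of the data costs at most the same amount again.
\end{example}

Section \ref{s3} constructs $\TT$ and states a more general theorem, which assumes that $a$ and $\partial a$ can be estimated at the current state from the past. Section \ref{s4} verifies this assumption, and Section \ref{s5} prepares the Gaussian approximation. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{s6}, Theorem \ref{t3} in Section \ref{s7}, and the general theorem in Section \ref{s8}.

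\section{Transformation of the data and a generalized equivalence theorem}\label{s3}

We allow the coefficients of the scheme to be frozen over blocks of $N\ge1$ steps. Put $\uk=N\lfloor k/N\rfloor$, $\bar X_0=x_0$ and
\begin{equation}\label{frozen}
\bar X_{k+1}=\bar X_k+V_k,\qquad V_k=hb(\bar X_\uk)+\sqrt h\,a(\bar X_\uk)^{1/2}\xi_{k+1}.
\end{equation}
Denote the law of $(\bar X_k)_{1\le k\le n}$ by $Q^{n,N}_\theta$, so that $Q^{n,1}_\theta=Q_\theta^n$. Let $\F_k=\sigma(\bar X_0,\dots,\bar X_k)$. Burkholder's inequality gives
\begin{equation}\label{incr}
\|\bar X_k-\bar X_l\|_q\le C_q\sqrt{|k-l|h}\qquad\text{if }|k-l|h\le3.
\end{equation}

Let $\mathcal K$ be the set of pairs $(\hat a,\hat A)$ in which $\hat a$ is a symmetric matrix with $M^{-1}I\le\hat a\le MI$, and $\hat A$ is a linear map from $\R^d$ to the symmetric matrices with $|\hat A|\le M$. For $\ep>0$, consider the following conditions.
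\begin{description}
\item[{[H1]}] $\varpi(\sqrt{Nh})\le\ep$.
\item[{[H2]}] There are an integer $0\le k_0\le n\ep^2$ and $\mathcal K$-valued Borel functions $(\hat a_k,\hat A_k)$ of $(\bar X_0,\dots,\bar X_k)$, $0\le k<n$, none of which depends on $\theta$, with the following properties. For $k<k_0$, $\hat A_k=0$. For $k\ge k_0$ and all $\theta\in\Theta$, the error
\[
\rho_k=|\hat a_k-a(\bar X_\uk)|+|\hat A_k-\partial a(\bar X_\uk)|
\]
satisfies $\|\rho_k\|_4\le\ep$.
\end{description}

To $(\hat a,\hat A)\in\mathcal K$ we attach a symmetric bilinear map $\Lambda:\R^d\times\R^d\to\R^d$. Write $\hat A[y]=\sum_jy^j\hat A_j$ and $E_j=\hat a^{-1}\hat A_j\hat a^{-1}$, and set
\[
\Lambda^i_{jk}=\frac12\sum_l\hat a_{il}\big\{(E_j)_{lk}+(E_k)_{lj}-(E_l)_{jk}\big\}.
\]
By substitution, the matrix $\Lambda[y,\cdot]=(\sum_j\Lambda^i_{jk}y^j)_{ik}$ satisfies
\begin{equation}\label{chris}
\Lambda[y,\cdot]\,\hat a+\hat a\,\Lambda[y,\cdot]^\star=\hat A[y]\qquad(y\in\R^d).
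\end{equation}
For a matrix $S$, we write $\Lambda[S]=(\sum_{j,k}\Lambda^i_{jk}S_{jk})_i$. When $(\hat a,\hat A)=(a(x),\partial a(x))$, the $-\Lambda^i_{jk}$ are the Christoffel symbols of the metric $a^{-1}$ at $x$.

Fix a smooth compactly supported function $\varsigma$ equal to $1$ near $0$, and put
\[
\psi(y)=y-\tfrac12\varsigma(y/r_0)\Lambda[y,y].
\]
We choose $r_0=r_0(d,M)$ so small that $|\partial\psi-I|\le1/4$ for all $(\hat a,\hat A)\in\mathcal K$. Then $\psi$ is a diffeomorphism of $\R^d$. The derivatives of $\psi$ and $\psi^{-1}$ of each positive order are bounded uniformly over $\mathcal K$. The function ${\sf q}=\psi^{-1}-\mathrm{id}$ satisfies
\begin{equation}\label{q}
|{\sf q}(u)-{\sf q}(u')|\le\tfrac13|u-u'|,\qquad|{\sf q}(u)|\le C|u|^2,\qquad
\big|{\sf q}(u)-\tfrac12\Lambda[u,u]\big|\le C|u|^3.
\end{equation}
Let $\Lambda_k,\psi_k,{\sf q}_k$ be the objects attached to $(\hat a_k,\hat A_k)$.

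Given $\lambda>0$, define a sequence $X'$ recursively, starting from $X'_0=x_0$. Put
\[
e_k=X'_k-\bar X_k,\qquad D_k=X'_k-\bar X_\uk.
\]
Let $B_k=\frac12\hat A_k[D_k]\hat a_k^{-1}$ if this matrix has norm at most $1/2$, and $B_k=0$ otherwise. Define $X'_{k+1}$ by
\begin{equation}\label{T}
\psi_k(X'_{k+1}-X'_k)=(I+B_k)V_k-\frac h2\Lambda_k[\hat a_k]-\lambda he_k.
\end{equation}
Given the past, (\ref{T}) is a diffeomorphic correspondence between $\bar X_{k+1}$ and $X'_{k+1}$. Hence
\[
\TT:(\bar X_k)_{1\le k\le n}\mapsto(X'_k)_{1\le k\le n}
\]
is a Borel bijection with Borel inverse, and $\sigma(X'_0,\dots,X'_k)=\F_k$.

Each part of (\ref{T}) has its own role. The map $\psi_k$ produces the skewness of a diffusion increment, and the term $\frac h2\Lambda_k[\hat a_k]$ corrects the mean. The last term keeps $X'$ close to $\bar X$. The factor $I+B_k$ changes the covariance of $V_k/\sqrt h$ into
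\[
\Sigma_k=(I+B_k)\,a(\bar X_\uk)\,(I+B_k)^\star,
\]
which approximates $a(X'_k)$.

\begin{theorem}\label{t4}
There is a constant $\lambda_0=\lambda_0(d,M)\ge2$ with the following property. Assume {\rm[A1]}, {\rm[A2]}, {\rm[H1]} and {\rm[H2]} with $\ep\le1/\lambda_0$, and let $\lambda=\lambda_0\ep/\sqrt h$. Then, for all $\theta\in\Theta$,
\[
\KL\big(Q^{n,N}_\theta\circ\TT^{-1}\,\big|\,P_\theta^n\big)+\sum_{k<n}E\big[|\Sigma_k-a(X'_k)|^2\big]\le CNT\ep^2.
\]
\end{theorem}

The proof is in Section \ref{s8}. For $N=1$ and fixed $T$, the theorem asks only for consistency of the estimators, at any rate.

\section{Nondegeneracy of the local design}\label{s4}

We assume [A1] and [A2] and work with the scheme (\ref{frozen}). Let $K$ be a positive integer with $\tau=Kh\le1$, and put
\[
\ep_K=\frac{\sqrt h}\tau+\varpi(\sqrt\tau).
\]
The $i$-th \emph{window} is the set of indices $\{iK,\dots,iK+K-1\}$. Fix $i$ with $(i+1)K\le n$, and let $z=\bar X_{iK}$. Sums over $k$ in this section run over this window. Define
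\[
\varphi_k=\Big(1,\frac{\bar X_k-z}{\sqrt\tau}\Big)\in\R^{1+d},\qquad
\Gamma=\frac1K\sum_k\varphi_k^{\otimes2},\qquad
\chi=\inf_{|u|=1}\Gamma[u^{\otimes2}].
\]
The random variable $\chi$ plays the role of the key index of Uchida and Yoshida (2012) for a volatility that is affine on the window.

\subsection{A preliminary estimate}

\begin{lemma}\label{l1}
Let $f_k=v_0+v\cdot(\bar X_k-z)/\sqrt\tau$, where $v_0\in\R$ and $v$ is a unit vector. For all $L,s>0$,
\[
P\Big[\frac1K\sum_kf_k^2\le s\Big]\le C_L(s^L+K^{-L}).
\]
\end{lemma}

\begin{proof}
We may assume that $K\ge4$ and that $s$ is small. Number the window by $k=0,\dots,K-1$. Given the past, $f_{k+1}-f_k$ is Gaussian, with variance in $[1/(MK),M/K]$ and mean at most $M/K$ in absolute value. Put $\pi_k=\min(k,K-1-k)/K$. These weights vanish at both ends, so summation by parts gives
\begin{align}
\sum_k\pi_k(f_{k+1}-f_k)^2&=\sum_k\pi_k(f_{k+1}^2-f_k^2)-2\sum_k\pi_kf_k(f_{k+1}-f_k)\nonumber\\
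&\le\frac1K\sum_kf_k^2+2\Big|\sum_k\pi_kf_k(f_{k+1}-f_k)\Big|.\label{parts}
\end{align}
The compensator of the left-hand side is at least $1/(8M)$, and its martingale part has $L^q$-norm at most $C_qK^{-1/2}$. Thus the left-hand side exceeds $1/(16M)$ outside an event of probability at most $C_LK^{-L}$.

Suppose that $K^{-1}\sum f_k^2\le s$. The compensator of the last sum in (\ref{parts}) is then at most $M\sqrt s$ in absolute value. Its martingale part ${\sf m}$ has predictable variation $\langle{\sf m}\rangle\le Ms$. For small $s$, (\ref{parts}) therefore forces $|{\sf m}|\ge1/(64M)$ outside the event above. Since ${\sf m}$ has conditionally Gaussian increments, the exponential martingale inequality gives
\[
P\big[|{\sf m}|\ge1/(64M),\ \langle{\sf m}\rangle\le Ms\big]\le2e^{-c/s}.\qedhere
\]
\end{proof}

\subsection{Nondegeneracy of the index $\chi$ and estimation of the derivative}

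\begin{proposition}\label{p1}
For every $L>0$ and all $r\ge1/K$, $P[\chi\le r]\le C_Lr^L$.
\end{proposition}

\begin{proof}
We may assume that $r$ is small. By (\ref{incr}), $\|\Tr\,\Gamma\|_q\le C_q$ for every $q$. Fix a unit vector $u=(u_0,u')$.

If $|u'|\le r^{1/4}$, then $\Gamma[u^{\otimes2}]^{1/2}\ge|u_0|-r^{1/4}(\Tr\,\Gamma)^{1/2}$. So $\Gamma[u^{\otimes2}]\le2r$ implies $\Tr\,\Gamma\ge r^{-1/2}/4$. If $|u'|>r^{1/4}$, we apply Lemma \ref{l1} to $f_k=u\cdot\varphi_k/|u'|$ with $s=2\sqrt r$. In both cases,
\[
P\big[\Gamma[u^{\otimes2}]\le2r\big]\le C_Lr^L\qquad\text{for every }L.
\]

Take an $(r^2/2)$-net of the unit sphere with at most $Cr^{-2d}$ points. If $\chi\le r$ and $\Tr\,\Gamma\le1/r$, then $\Gamma[u^{\otimes2}]\le2r$ at some point of the net. A union bound completes the proof.
\end{proof}

If $\chi>0$, let $(\check a,\check A)$ be the minimizer of
\[
\sum_k\big|h^{-1}V_k^{\otimes2}-\check a-\check A[\bar X_k-z]\big|^2.
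\]
If $\chi=0$, let $(\check a,\check A)=(I,0)$. Let $(a^{(i)},A^{(i)})$ be the Euclidean projection of $(\check a,\check A)$ onto $\mathcal K$. It is $\F_{(i+1)K}$-measurable.

\begin{proposition}\label{p2}
Suppose that $N\ep_K^2\le1$. For every $q\ge2$,
\begin{equation}\label{est}
\|a^{(i)}-a(z)\|_q\le C_q\sqrt\tau\,\ep_K,\qquad\|A^{(i)}-\partial a(z)\|_q\le C_q\ep_K.
\end{equation}
Moreover, {\rm[H1]} and {\rm[H2]} hold with $\ep=C\ep_K$.
\end{proposition}

\begin{proof}
We have $\ep_K\ge\sqrt h/\tau$ and $\ep_K\ge\sqrt\tau$, and hence $\ep_K^4\ge h/\tau$. It follows that
\begin{equation}\label{sizes}
K^{-1/2}\le\sqrt\tau\,\ep_K,\qquad Nh\le h\ep_K^{-2}\le\tau\ep_K^2\le\tau.
\end{equation}
Put $R_k=h^{-1}V_k^{\otimes2}-a(z)-\partial a(z)[\bar X_k-z]$. On $\{\chi>0\}$, the normal equations read
\[
\big(\check a-a(z),\ \sqrt\tau(\check A-\partial a(z))\big)=\Gamma^{-1}\frac1K\sum_k\varphi_k\otimes R_k.
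\]
The martingale differences $R_k-E[R_k|\F_k]$ are bounded in every $L^q$, and
\[
|E[R_k|\F_k]|\le C\big(h+|\bar X_k-\bar X_\uk|\big)+|\bar X_k-z|\,\varpi(|\bar X_k-z|).
\]
By Burkholder's inequality, (\ref{mod}), (\ref{incr}) and (\ref{sizes}),
\[
\Big\|\frac1K\sum_k\varphi_k\otimes R_k\Big\|_q\le C_q\big(K^{-1/2}+\sqrt{Nh}+\sqrt\tau\,\varpi(\sqrt\tau)\big)\le C_q\sqrt\tau\,\ep_K.
\]

Proposition \ref{p1} gives $\|\chi^{-1}1_{\{\chi>1/K\}}\|_q\le C_q$. The set $\mathcal K$ is a product of two convex sets, so the projection increases neither of the two errors. H\"older's inequality now bounds the errors on $\{\chi>1/K\}$ as required. On $\{\chi\le1/K\}$ the errors are at most $C$, and this event has probability at most $C_qK^{-q/2}$. With (\ref{sizes}), this proves (\ref{est}).

Condition [H1] follows from $Nh\le\tau$. For [H2], take $k_0=K$, and note that $K=n\tau/T\le2n\ep_K^2$. Put $(\hat a_k,\hat A_k)=(I,0)$ for $k<K$. For $k$ in window $i+1$, put $(\hat a_k,\hat A_k)=(a^{(i)},A^{(i)})$. For such $k$,
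\[
\rho_k\le|a^{(i)}-a(z)|+|A^{(i)}-\partial a(z)|+C\varpi(|\bar X_\uk-z|).
\]
Since $|\uk-iK|\le3K$, we obtain $\|\rho_k\|_4\le C\ep_K$.
\end{proof}

\section{A coupling of Wishart and Gaussian matrices}\label{s5}

For a positive integer $k$, let ${\sf W}(k,\Sigma)$ be the law of $\sum_{l=1}^kv_l^{\otimes2}$ with independent $v_l\sim N(0,\Sigma)$. The singular case $k<d$ is allowed.

We use one result of Bobkov (2018). The standardized sum of $k$ i.i.d.\ real variables with a finite sixth moment is at $L^4$-Wasserstein distance $O(k^{-1/2})$ from $N(0,1)$.

\begin{lemma}\label{l2}
Let $\nu$ be a positive integer and $p$ a power of two. One can construct, on one probability space, an i.i.d.\ sequence $W_1,\dots,W_p$ with law ${\sf W}(\nu,I)$ and an i.i.d.\ sequence $G_1,\dots,G_p$ of GOE matrices with the following property. If nonrandom symmetric matrices $g_j$ satisfy
\begin{equation}\label{g}
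|g_j|\le\delta,\qquad|g_j-g_{j'}|^2\le\eta|j-j'|\qquad(1\le j,j'\le p),
\end{equation}
then
\[
\Big\|\sum_jg_j\big[W_j-\nu I-\sqrt\nu\,G_j\big]\Big\|_4^2\le C(\delta^2+\eta p\log p).
\]
\end{lemma}

\begin{proof}
\emph{One matrix.} For every $k$, there is a coupling of $S\sim{\sf W}(k,I)$ with a GOE matrix $G$ such that
\begin{equation}\label{one}
\|S-kI-\sqrt k\,G\|_4\le C.
\end{equation}
For $k<d$, any coupling will do. For $k\ge d$, use the Bartlett decomposition $S=\ell\ell^\star$. Here $\ell$ is lower triangular with independent entries, $\ell_{ii}^2$ is chi-square with $k-i+1$ degrees of freedom, and $\ell_{ij}\sim N(0,1)$ for $i>j$. By Bobkov's result, there are independent $G_{ii}\sim N(0,2)$, independent of the off-diagonal entries, with $\|\ell_{ii}^2-k-\sqrt kG_{ii}\|_4\le C$. Put $G_{ij}=G_{ji}=\ell_{ij}$ for $i>j$. Since $\|\ell_{jj}-\sqrt k\|_q\le C_q$, (\ref{one}) follows.

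\emph{One split.} Let $S',S''$ be independent with law ${\sf W}(k,I)$. Put $S=S'+S''$ and $D=S'-S''$. We claim that $(S,D)$ can be coupled with a GOE matrix $G$ \emph{independent of $S$} so that
\begin{equation}\label{split}
\|D-\sqrt{2k}\,G\|_4\le C.
\end{equation}
For $2k<d$, take $G$ independent of $(S,D)$. Let $2k\ge d$. The two factors in the polar decomposition of a standard Gaussian $d\times2k$ matrix are independent. Hence $S^{-1/2}DS^{-1/2}$ is independent of $S$.

Take two independent copies $(\tilde S',G')$ and $(\tilde S'',G'')$ of the coupling (\ref{one}), independent of $S$. Let $\tilde S=\tilde S'+\tilde S''$ and $\tilde D=\tilde S'-\tilde S''$, and set
\[
U=\tilde S^{-1/2}\tilde D\tilde S^{-1/2},\qquad D=S^{1/2}US^{1/2},\qquad G=(G'-G'')/\sqrt2.
\]
Then $(S,D)$ has the required law, and $\|\tilde D-\sqrt{2k}G\|_4\le C$.

Both $S^{1/2}$ and $\tilde S^{1/2}$ differ from $\sqrt{2k}\,I$ by at most $C_q$ in $L^q$, because $|\sqrt s-\sqrt{2k}|\le|s-2k|/\sqrt{2k}$ for each eigenvalue $s$. Also $\|U\|_q\le C_qk^{-1/2}$. Indeed, $-I\le U\le I$ always, and $|U|\le|\tilde D|/k$ on the event $\{\tilde S\ge kI\}$, whose complement has probability at most $C_qk^{-q/2}$. Therefore
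\[
\|D-\tilde D\|_4=\|S^{1/2}US^{1/2}-\tilde S^{1/2}U\tilde S^{1/2}\|_4\le C,
\]
which proves (\ref{split}).

\emph{The tree.} For a dyadic interval $J\subset\{1,\dots,p\}$ with halves $J',J''$, write $S_J=\sum_{j\in J}W_j$ and $D_J=S_{J'}-S_{J''}$. First draw the total sum $S_*$ and a GOE matrix $G_*$ by (\ref{one}). Then go through the intervals $J$ with $|J|\ge2$ in order of decreasing length. At each of them, use fresh randomness to draw $(D_J,G_J)$ given $S_J$, according to (\ref{split}) with $2k=\nu|J|$.

This produces $W_1,\dots,W_p$ with the required joint law, together with independent GOE matrices $G_*$ and $G_J$. Let $(G_j)$ be the sequence that has these matrices as its orthonormal Haar coefficients. The $G_j$ are again independent GOE matrices.

Put $R_*=S_*-\nu pI-\sqrt{\nu p}\,G_*$ and $R_J=D_J-\sqrt{\nu|J|}\,G_J$. Writing $\bar g$ for averages, the Haar expansion gives
\[
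\sum_jg_j\big[W_j-\nu I-\sqrt\nu\,G_j\big]=\bar g_*[R_*]+\frac12\sum_J(\bar g_{J'}-\bar g_{J''})[R_J].
\]
The conditional law of $D_J$ given $S_J$ is symmetric. So the $R_J$ are martingale differences in the order of construction. By Burkholder's inequality, the squared $L^4$-norm of the last sum is at most
\[
C\sum_J|\bar g_{J'}-\bar g_{J''}|^2\le C\eta\sum_J|J|\le C\eta p\log p.
\]
The first term has $L^4$-norm at most $C\delta$.
\end{proof}

Let $L_g$ be the density of $\bigotimes_j{\sf W}(\nu,I+g_j)$ with respect to $\bigotimes_j{\sf W}(\nu,I)$, evaluated at $(W_j)$. Let $L'_g$ be the density of the law of $(\sqrt\nu g_j+G_j)_j$ with respect to that of $(G_j)_j$, evaluated at $(G_j)$.

\begin{lemma}\label{l3}
Suppose that {\rm(\ref{g})} holds with $\delta\le1/2$ and $\nu p\delta^2\le1$. In the coupling of Lemma \ref{l2},
\[
E\Big[\big(\sqrt{L_g}-\sqrt{L'_g}\big)^2\Big]\le C(\delta^2+\eta p\log p).
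\]
\end{lemma}

\begin{proof}
Put $g_j^\circ=I-(I+g_j)^{-1}=g_j+O(\delta^2)$. Then
\begin{align*}
\log L_g&=\frac12\sum_jg_j^\circ[W_j-\nu I]+\frac\nu2\sum_j\big\{\Tr\,g_j^\circ+\log\det(I-g_j^\circ)\big\},\\
\log L'_g&=\frac{\sqrt\nu}2\sum_jg_j[G_j]-\frac\nu4\sum_j|g_j|^2.
\end{align*}
The nonrandom terms differ by at most $C\nu p\delta^3\le C\delta$. Replacing $g_j^\circ$ by $g_j$ in the first sum costs at most $C\sqrt{\nu p}\,\delta^2\le C\delta$ in $L^4$. Lemma \ref{l2} thus gives
\[
\|\log L_g-\log L'_g\|_4^2\le C(\delta^2+\eta p\log p).
\]
Moreover, $E[L_g^2]=\prod_j\det(I-g_j^2)^{-\nu/2}\le C$ and $E[(L'_g)^2]=\exp(\frac\nu2\sum_j|g_j|^2)\le C$. The claim follows from the inequality $(\sqrt x-\sqrt y)^2\le\frac14(x+y)(\log x-\log y)^2$ and the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s6}

\noindent{\bf Proof of Theorem \ref{t1}.}
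The first inequality in (\ref{main}) holds because $\TT$ and $\TT^{-1}$ can both be used as kernels. If $\ep_K$ is below a sufficiently small constant, the second follows from Proposition \ref{p2} and Theorem \ref{t4} with $N=1$. Otherwise it holds for the identity map, after enlarging $C$.

For (i), take $K=\lfloor h^{-2/3}\rfloor$. For (ii), take $K=\lfloor h^{-\beta/(\beta+1)}\rfloor$. For (iii), use the known values $\hat a_k=a(\bar X_k)$ and $\hat A_k=\partial a(\bar X_k)$. Then [H1] and [H2] hold with $N=1$, $k_0=0$ and $\ep=\varpi(\sqrt h)$, and we conclude in the same way.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{t2}.}
All limits below are uniform in $\theta\in\Theta_\beta$, and $n$ is large. Put $\nu=N-1$ and
\[
\ep'=H^{(\beta-1)/(2\beta+2)}.
\]
The assumption on $N$ gives
\begin{equation}\label{small}
N\ep'^2\le n^{-\gamma_0},\qquad\text{where }\gamma_0=\frac{\beta-1-2\beta\kappa}{\beta+1}>0.
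\end{equation}

\emph{Step 1: separation of the design from the noise.}
Apply Proposition \ref{p2} with $K=\lfloor h^{-\beta/(\beta+1)}\rfloor$, for which $\ep_K\le C\ep'$. By Theorem \ref{t4} and (\ref{small}), $\cP_n$ is asymptotically equivalent to $(Q_\theta^{n,N})_\theta$.

The fewer than $N$ increments after index $mN$ can be discarded. Indeed, regenerating them as independent $N(0,h\hat a_{mN})$ vectors costs an entropy of at most $CN(E[\rho_{mN}^2]+h)\le CN\ep'^2$.

Put $x_j=\bar X_{jN}$. Given the past, the $N$ increments of block $j$ are i.i.d.\ with law $N(hb(x_j),ha(x_j))$. An orthogonal change of variables turns them into their normalized sum and $\nu$ contrasts. The contrasts are i.i.d.\ $N(0,ha(x_j))$ and independent of the sum. The sums generate the Euler scheme $(x_j)$ with step $H$, and later blocks do not depend on the contrasts.

By sufficiency, we are left with the following experiment. We observe the Euler design $(x_j)$ and, conditionally on it, independent matrices $W_j\sim{\sf W}(\nu,a(x_j))$, $j<m$.

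\emph{Step 2: a pilot.}
Apply Section \ref{s4} to the Euler design. It is the scheme (\ref{frozen}) with step $H$, blocks of length one and $m$ steps. Use windows of $K'=\lfloor H^{-\beta/(\beta+1)}\rfloor$ indices, and let $\tau'=K'H$. For window $i$, with initial point $z_i$, put
\[
\tilde a^{(i)}(x)=a^{(i)}+A^{(i)}[x-z_i].
\]
Attach the indices of an incomplete last window to the preceding window. For $j$ in window $i$, let $\tilde a_j$ be the projection of $\tilde a^{(i)}(x_j)$ onto the set of matrices between $(2M)^{-1}I$ and $2MI$.

Fix $0<\iota<\gamma_0/8$. We use (\ref{est}), (\ref{incr}), Markov's inequality with a high moment, and a union bound. They show that the following inequalities hold for all $i,j,j'$ on an event $\Omega_n$ whose probability tends to $1$:
\[
|a^{(i)}-a(z_i)|\le n^\iota\sqrt{\tau'}\ep',\qquad|A^{(i)}-\partial a(z_i)|\le n^\iota\ep',\qquad|x_j-x_{j'}|\le n^\iota\sqrt{|j-j'|H}.
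\]
On $\Omega_n$, the points of window $i$ lie in the ball with center $z_i$ and radius $2n^\iota\sqrt{\tau'}$. On this ball,
\[
|\partial(a-\tilde a^{(i)})|\le Cn^\iota\ep',\qquad|a-\tilde a^{(i)}|\le Cn^{2\iota}\sqrt{\tau'}\ep'.
\]
In particular, the projection has no effect. The function $(\tilde a^{(i)})^{-1/2}(a-\tilde a^{(i)})(\tilde a^{(i)})^{-1/2}$ has Lipschitz constant at most $Cn^{2\iota}\ep'$ on the ball. Hence, within each window, the matrices
\[
g_j=\tilde a_j^{-1/2}a(x_j)\tilde a_j^{-1/2}-I
\]
satisfy (\ref{g}) on $\Omega_n$, with
\[
\delta=Cn^{2\iota}\sqrt{\tau'}\ep',\qquad\eta=Cn^{6\iota}\ep'^2H.
\]
Since $\tau'^2\ep'^2\le H$, we have
\begin{equation}\label{d4}
n\delta^4\le Cn^{8\iota}N\ep'^2\to0.
\end{equation}
So $(\tilde a_j)$ is a pilot.

\emph{Step 3: Gaussian approximation.}
By (\ref{d4}) and $N\le n^{1/4}$, we have $N\delta^2\to0$. Let $p$ be the largest power of two with $Np\delta^2\le1$. Cut each window into pieces of length $p$ and at most $\log_2p$ shorter pieces whose lengths are powers of two. This partition is nonrandom, and it has at most $2n\delta^2+C\tau'^{-1}\log n$ pieces.

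Let $\mathbb P$ be the product, over the pieces, of the couplings of Lemma \ref{l2}. Let ${\bf L}_g$ and ${\bf L}'_g$ be the products of the corresponding densities. Squared Hellinger distances are subadditive over products. For the matrices $g_j$ arising on $\Omega_n$, Lemma \ref{l3} therefore gives
\begin{equation}\label{hell}
\|{\bf L}_g\mathbb P-{\bf L}'_g\mathbb P\|^2\le C\Big(n\delta^4+\frac{\delta^2\log n}{\tau'}+\eta m\log n\Big)\le Cn^{8\iota}N\ep'^2\log n\to0.
\end{equation}

Consider the conditional law under $\mathbb P$ of the Gaussian matrices given the Wishart matrices. It is a kernel that does not depend on $g$. It maps $\bigotimes_j{\sf W}(\nu,I+g_j)$ to the Gaussian marginal of ${\bf L}_g\mathbb P$. By (\ref{hell}), this marginal is within $o(1)$ of the law of $(\sqrt\nu g_j+G_j)_j$. The opposite conditional law does the same in the other direction.

Given the design, we apply these two kernels to the normalized observations
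\[
\tilde a_j^{-1/2}W_j\tilde a_j^{-1/2}\sim{\sf W}(\nu,I+g_j)\qquad\text{and}\qquad
\sqrt\nu\big(\tilde a_j^{-1/2}y_j\tilde a_j^{-1/2}-I\big)=\sqrt\nu g_j+G_j,
\]
respectively. Since $P[\Omega_n]\to1$, we obtain $\Delta(\cP_n,\cG_n)\to0$ for the Euler design and the pilot of Step 2.

\emph{Step 4: the diffusion design.}
Apply Proposition \ref{p2} and Theorem \ref{t4} to the Euler design, with the windows of Step 2. Denote the resulting sequence by $(x'_j)$, and the associated matrices by $B_j$ and $\Sigma_j$. Put
\[
y'_j=(I+B_j)y_j(I+B_j)^\star,\qquad\tilde a'_j=(I+B_j)\tilde a_j(I+B_j)^\star.
\]
The map $(x,y)\mapsto(x',y')$ is a bijection, and $\tilde a'_j$ is a function of $x'$.

The GOE law is invariant under orthogonal conjugation. So, given $x'$, the $y'_j$ have the form (\ref{gauss}) with pilot $\tilde a'_j$, except that their means are $\Sigma_j$. By the chain rule and Theorem \ref{t4}, the entropy of the law of $(x',y')$ with respect to the model (\ref{gauss}) with the diffusion design is at most
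\[
C\ep'^2+CN\sum_jE\big[|\Sigma_j-a(x'_j)|^2\big]\le CN\ep'^2\to0.
\]
Further,
\[
|\tilde a'_j-a(x'_j)|^4\le C|\tilde a_j-a(x_j)|^4+C|\Sigma_j-a(x'_j)|^2.
\]
Thus $(\tilde a'_j)$ satisfies (\ref{pilot}) under the law of $x'$. That law is within $o(1)$ of the law of the thinned diffusion, so $(\tilde a'_j)$ is a pilot for the diffusion design.

\emph{Step 5: other pilots, and the logarithm.}
Fix either design, and let $\tilde a_j$ and $a_j^*$ be two pilots. With $O_j=(a_j^*)^{1/2}\tilde a_j^{-1/2}$, the invertible map
\[
y_j\mapsto\tilde a_j+O_j(y_j-\tilde a_j)O_j^\star
\]
changes the noise for the first pilot into the noise for the second. The new mean differs from $a(x_j)$ by at most $C|a_j^*-\tilde a_j|\,|\tilde a_j-a(x_j)|$. Given the design, the entropy caused by this error is at most
\[
CN\sum_j|a_j^*-\tilde a_j|^2|\tilde a_j-a(x_j)|^2.
\]
By (\ref{pilot}), this tends to $0$ in probability. So the two pilots give asymptotically equivalent experiments.

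If $d=1$, the invertible map $y_j\mapsto\log\tilde a_j+(y_j-\tilde a_j)/\tilde a_j$ produces the noise of (\ref{glog}). The new mean is $\log a(x_j)+O(|\tilde a_j-a(x_j)|^2)$. The same argument gives $\Delta(\cG_n,\cG_n^{\log})\to0$.\qed

\section{The critical smoothness: proof of Theorem \ref{t3}}\label{s7}

A diffusion spends more time where its volatility is small. When $a$ oscillates on the scale of one increment, this effect carries information that the Euler scheme does not have.

We may assume that $x_0=0$. Fix $0<u\le1/2$. For $v\in\{0,u\}$, let $\theta_v$ be the parameter with $b=0$ and
\[
a(x)=\mathrm{diag}\big(1+vn^{-1/2}\cos(2\sqrt n\,x^1),\,1,\dots,1\big).
\]
Both parameters belong to $\Theta_1$. Let $\Phi$ be the standard normal distribution function.

\emph{The diffusion.} The process $Y_s=2\sqrt nX^1_{s/n}$ is a martingale with $d\langle Y\rangle_s=4(1+vn^{-1/2}\cos Y_s)\,ds$. By It\^o's formula, $\cos2Y_{t+1}-e^{-8}\cos2Y_t$ is the sum of a martingale increment with bounded variance and a term of order $n^{-1/2}$. Summing over $t=k+s$, we obtain
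\begin{equation}\label{lln}
\sup_{0\le s\le1}\Big\|\frac1n\sum_{k<n}\cos2Y_{k+s}\Big\|_2\to0.
\end{equation}
So the corresponding averages of $\cos^2Y_{k+s}$ and $\sin^2Y_{k+s}$ tend to $1/2$. With $r=e^{-2}$, It\^o's formula also gives
\[
\cos Y_{k+1}-r\cos Y_k=-\frac{2v}{\sqrt n}\int_0^1e^{-2(1-s)}\cos^2Y_{k+s}\,ds-\int_0^1e^{-2(1-s)}\sin Y_{k+s}\,dY_{k+s}.
\]
By (\ref{lln}) and the martingale central limit theorem,
\[
\frac1{\sqrt n}\sum_{k<n}(\cos Y_{k+1}-r\cos Y_k)\to^dN\Big(-\frac{v(1-r)}2,\ \frac{1-r^2}2\Big)\qquad\text{under }\theta_v.
\]
The left-hand side is a function of the data. The means of the two limits are $u\sigma_0$ standard deviations apart, where
\[
\sigma_0^2=\frac{1-r}{2(1+r)}>\frac14
\]
because $r<1/3$. Consequently,
\begin{equation}\label{tvp}
\liminf_n\|P^n_{\theta_u}-P^n_{\theta_0}\|\ge2\Phi(u\sigma_0/2)-1.
\end{equation}

\emph{The Euler scheme.} Under $\theta_0$, it is a sampled Wiener process. Put $g_k=un^{-1/2}\cos(2\sqrt n\,\bar X_k^1)$. Then $\sum_kg_k^2\to u^2/2$ in probability by (\ref{lln}), and
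\[
\log\frac{dQ^n_{\theta_u}}{dQ^n_{\theta_0}}=\sum_{k<n}\Big\{\frac{g_k}2\big((\xi^1_{k+1})^2-1\big)-\frac{g_k^2}4\Big\}+o_p(1)\to^dN\Big(-\frac{u^2}8,\frac{u^2}4\Big).
\]
The total variation distance is the expectation of $(1-dQ^n_{\theta_u}/dQ^n_{\theta_0})_+$ under $\theta_0$. Hence
\begin{equation}\label{tvq}
\|Q^n_{\theta_u}-Q^n_{\theta_0}\|\to2\Phi(u/4)-1.
\end{equation}
Markov kernels do not increase total variation distances. So (\ref{tvp}) and (\ref{tvq}) give
\[
\liminf_n\Delta(\cP_n,\cQ_n)\ge\Phi(u\sigma_0/2)-\Phi(u/4)>0.
\]

\emph{The Gaussian experiments.} Now put $g_j=un^{-1/2}\cos(2\sqrt n\,x_j^1)$ for the Euler design. Under $\theta_0$, the argument for (\ref{lln}) with lag $N$ gives $N\sum_jg_j^2\to u^2/2$ in probability. The log likelihood ratio of the design has the same expansion as above, with predictable variation $\frac12\sum_jg_j^2$.

Given the design, the log likelihood ratio of $(y_j)$ is Gaussian. Its variance is $\frac{N-1}2\sum_jg_j^2\,(1+o_p(1))$, and its mean is minus half of its variance. For $\cG_n$ we use here that $\max_j|\tilde a_j-I|\to0$ in probability under $\theta_0$. The total log likelihood ratio again tends to $N(-u^2/8,u^2/4)$, and we conclude as before.\qed

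\section{Proof of Theorem \ref{t4}}\label{s8}

We first compare one step of a diffusion with a Gaussian law. No bound on transition densities is needed.

We use the superposition principle of Trevisan (2016, Theorem 2.5). Suppose that a weakly continuous curve $(\mu_t)_{0\le t\le h}$ of probability measures solves a Fokker--Planck equation in the sense of distributions. Suppose also that the diffusion matrix and the drift are Borel and integrable with respect to $\mu_t(dz)dt$. Then the associated martingale problem has a solution with marginals $\mu_t$.

\begin{lemma}\label{l4}
Let $Z$ be a diffusion started at $0$. Suppose that its drift $\gamma$ is bounded and Borel, and that its diffusion matrix $\alpha$ is bounded, uniformly elliptic and $C^1$ with bounded derivative. Let $\mu\in\R^d$ and let $\Sigma$ be positive definite. Put
\[
S_t=t\alpha(0)+\frac{t^2}h(\Sigma-\alpha(0)),\qquad0\le t\le h.
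\]
Let $\phi_t$ be the density of $N(t\mu,S_t)$, and define
\[
\tilde\gamma_t=\mu+\frac12\,\mathrm{div}\,\alpha+\frac12(\alpha-\dot S_t)\nabla\log\phi_t.
\]
Then
\[
\KL\big(N(h\mu,h\Sigma)\,\big|\,\mathcal L\{Z_h\}\big)\le\frac12\int_0^h\!\!\int\big|\alpha^{-1/2}(\tilde\gamma_t-\gamma)\big|^2\phi_t\,dz\,dt.
\]
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite. The matrix $S_t/t$ is a convex combination of $\alpha(0)$ and $\Sigma$, so $\phi_t$ is well defined for $t>0$. We have
\[
\partial_t\phi_t=\mathrm{div}\Big(-\mu\phi_t+\frac12\dot S_t\nabla\phi_t\Big)=\mathrm{div}\Big(-\tilde\gamma_t\phi_t+\frac12\mathrm{div}(\alpha\phi_t)\Big).
\]
By superposition, the martingale problem with coefficients $(\alpha,\tilde\gamma)$ has a solution ${\sf R}$ that starts at $0$ and has marginals $\phi_t$. Let ${\sf P}$ be the law of $Z$. Its martingale problem is well posed (Stroock and Varadhan 1979).

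On the path space, with coordinate process $(z_t)$, set
\[
\mathcal E_t=\int_0^t|\alpha^{-1/2}(\tilde\gamma_s-\gamma)|^2(z_s)\,ds,\qquad\sigma_L=h\wedge\inf\{t:\mathcal E_t\ge L\}.
\]
Let ${\sf R}_L$ follow ${\sf R}$ up to $\sigma_L$ and the dynamics of $Z$ afterwards. Novikov's condition allows us to remove the extra drift from ${\sf R}_L$ by Girsanov's theorem. By uniqueness, the resulting measure is ${\sf P}$. Hence
\[
\KL({\sf R}_L|{\sf P})=\tfrac12E_{\sf R}[\mathcal E_{\sigma_L}]\le\tfrac12E_{\sf R}[\mathcal E_h].
\]
As $L\to\infty$, ${\sf R}_L\to{\sf R}$ in total variation. By lower semicontinuity, $\KL({\sf R}|{\sf P})\le\frac12E_{\sf R}[\mathcal E_h]$. Passing to the marginals at time $h$ does not increase the entropy.
\end{proof}

\begin{lemma}\label{l5}
Assume {\rm[A1]}, {\rm[A2]} and $\varpi(\sqrt h)\le1$. Let $X^x$ be the diffusion {\rm(\ref{sde})} started at $x$. Let $\Lambda$ and $\psi$ be attached to $(\hat a,\hat A)\in\mathcal K$, and put $\rho=|\hat a-a(x)|+|\hat A-\partial a(x)|$. If $\mu\in\R^d$ and $(4M)^{-1}I\le\Sigma\le4MI$, then
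\begin{align*}
&\KL\big(N(h\mu,h\Sigma)\,\big|\,\mathcal L\{\psi(X_h^x-x)\}\big)\\
&\qquad\le C\Big\{|\Sigma-a(x)|^2+h\big|\mu-b(x)+\tfrac12\Lambda[\hat a]\big|^2+h\rho^2+h\varpi(\sqrt h)^2\Big\}.
\end{align*}
\end{lemma}

\begin{proof}
By It\^o's formula, $Z=\psi(X^x-x)$ is a diffusion whose coefficients at $z=\psi(y)$ are
\[
\alpha(z)=\partial\psi(y)\,a(x+y)\,\partial\psi(y)^\star,\qquad
\gamma(z)=\partial\psi(y)\,b(x+y)+\tfrac12\partial^2\psi(y)[a(x+y)].
\]
They satisfy the assumptions of Lemma \ref{l4}, with bounds depending only on $d$ and $M$. By (\ref{mod}) and [A2], both $\partial\alpha$ and $\gamma$ have modulus of continuity $C\varpi$.

At the origin, $\alpha(0)=a(x)$, $\gamma(0)=b(x)-\frac12\Lambda[a(x)]$, and
\[
\partial\alpha(0)[y]=\partial a(x)[y]-\Lambda[y,\cdot]\,a(x)-a(x)\,\Lambda[y,\cdot]^\star.
\]
By (\ref{chris}), $|\partial\alpha(0)|\le C\rho$. Hence
\begin{equation}\label{flat}
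|\partial\alpha(z)|+|\gamma(z)-\gamma(0)|\le C\big(\rho+\varpi(|z|)\big).
\end{equation}

Put $u=\mu-\gamma(0)$ and $\omega=|u|+\rho+\varpi(\sqrt h)$. A vector with density $\phi_t$ can be written as $z=z'+tu$, where $z'=t\gamma(0)+S_t^{1/2}\xi$ and $\xi\sim N(0,I)$. Let $\bar\xi=1+|\xi|$. Then
\[
|z'|\le C\sqrt t\,\bar\xi,\qquad|\nabla\log\phi_t(z)|\le\frac{C\bar\xi}{\sqrt t},\qquad\varpi(|z'|)+\varpi(|z|)\le C\bar\xi\omega,
\]
where the last bound uses (\ref{mod}). We apply (\ref{flat}) on the segment from $0$ to $z'$, and the bound $|\partial\alpha|\le C$ on the segment from $z'$ to $z$. This gives $|\alpha(z)-a(x)|\le C\sqrt t\,\bar\xi^2\omega$.

Finally, $\dot S_t-a(x)=2(t/h)(\Sigma-a(x))$. Altogether,
\[
|\tilde\gamma_t(z)-\gamma(z)|\le C\bar\xi^3\Big(\omega+\frac{\sqrt t}h|\Sigma-a(x)|\Big).
\]
By Lemma \ref{l4}, the entropy is at most $C(h\omega^2+|\Sigma-a(x)|^2)$. It remains to note that $|u|\le|\mu-b(x)+\frac12\Lambda[\hat a]|+C\rho$.
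\end{proof}

From now on, the hypotheses of Theorem \ref{t4} are in force. By [H1] and (\ref{mod}), $\sqrt h\le\sqrt{Nh}\le\ep$. In particular, $\lambda\ge\lambda_0$ and $\lambda h\le1$.

\begin{lemma}\label{l6}
If $\lambda_0=\lambda_0(d,M)$ is large enough, then $\|e_k\|_4+\|D_k\|_4\le C\sqrt{Nh}$ for all $k\le n$.
\end{lemma}

\begin{proof}
Put $U_k=(I+B_k)V_k-\frac h2\Lambda_k[\hat a_k]$. Applying $\psi_k^{-1}=\mathrm{id}+{\sf q}_k$ to (\ref{T}), we obtain
\begin{equation}\label{rec}
e_{k+1}=(1-\lambda h)e_k+r_k+F_k,
\end{equation}
where
\[
r_k={\sf q}_k(U_k-\lambda he_k)-{\sf q}_k(U_k),\qquad F_k=B_kV_k+{\sf q}_k(U_k)-\frac h2\Lambda_k[\hat a_k].
\]
By (\ref{q}), $|r_k|\le\lambda h|e_k|/3$. Induction on $k$ shows that ${\sf e}=\max_{k\le n}\|e_k\|_4$ is finite. By (\ref{incr}), $\|D_k\|_4\le{\sf e}+C\sqrt{Nh}$.

For $k<k_0$, we have $\hat A_k=0$, and so $F_k=0$. Let $k\ge k_0$. Given $\F_k$, the vector $U_k$ is Gaussian with mean $O(h)$ and covariance $h\Sigma_k$. Hence (\ref{q}) gives
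\[
E[F_k|\F_k]=hB_kb(\bar X_\uk)+\frac h2\Lambda_k[\Sigma_k-\hat a_k]+O(h^{3/2}).
\]
Since $|B_k|\le C|D_k|$ and $|\Sigma_k-\hat a_k|\le C|D_k|+\rho_k$, it follows that
\[
\|E[F_k|\F_k]\|_4\le Ch({\sf e}+\ep),\qquad\|F_k\|_4\le C\sqrt h\,({\sf e}+\sqrt{Nh}).
\]

Solving (\ref{rec}) gives
\[
e_k=\sum_{j<k}(1-\lambda h)^{k-1-j}(r_j+F_j).
\]
The sum of the weights and the sum of their squares are both at most $1/(\lambda h)$. We use Burkholder's inequality for the terms $F_j-E[F_j|\F_j]$, and the triangle inequality for the others. This yields
\[
{\sf e}\le\frac{\sf e}3+\frac{C_1}{\sqrt\lambda}({\sf e}+\sqrt{Nh})+\frac{C_1}\lambda({\sf e}+\ep),
\]
where $C_1=C_1(d,M)$ does not depend on $\lambda_0$. Choose $\lambda_0\ge2$ with $2C_1/\sqrt{\lambda_0}\le1/3$. Since $\ep/\lambda\le\sqrt h$, we obtain ${\sf e}\le C\sqrt{Nh}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t4}.}
We first show that
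\begin{equation}\label{sig}
|\Sigma_k-a(X'_k)|\le C|D_k|\big(\rho_k+\varpi(|D_k|)\big).
\end{equation}
If $B_k$ was set to $0$ by the truncation, then $|D_k|\ge c$, and (\ref{sig}) holds because its left-hand side is bounded.

Otherwise $B_k\hat a_k+\hat a_kB_k^\star=\hat A_k[D_k]$. Therefore
\[
\Sigma_k=a(\bar X_\uk)+\partial a(\bar X_\uk)[D_k]+O\big(|D_k|\rho_k+|B_k|^2\big).
\]
Here $|B_k|\le C(|D_k|\wedge1)\le C\varpi(|D_k|)$. On the other hand, [A2] gives
\[
a(X'_k)=a(\bar X_\uk)+\partial a(\bar X_\uk)[D_k]+O\big(|D_k|\varpi(|D_k|)\big).
\]
This proves (\ref{sig}).

Given $\F_k$, the right-hand side of (\ref{T}) has law $N(h\mu_k,h\Sigma_k)$, where
\[
\mu_k=(I+B_k)b(\bar X_\uk)-\tfrac12\Lambda_k[\hat a_k]-\lambda e_k.
\]
We have $(4M)^{-1}I\le\Sigma_k\le4MI$, and
\begin{align*}
\big|\mu_k-b(X'_k)+\tfrac12\Lambda_k[\hat a_k]\big|&\le C\varpi(|D_k|)+\lambda|e_k|,\\
|\hat a_k-a(X'_k)|+|\hat A_k-\partial a(X'_k)|&\le\rho_k+C\varpi(|D_k|).
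\end{align*}

Let $\mathcal H_k$ be the entropy of the conditional law of $X'_{k+1}$ given $\F_k$, with respect to the transition law of the diffusion over time $h$ from $X'_k$. Entropy is invariant under the bijection $y\mapsto\psi_k(y-X'_k)$. So Lemma \ref{l5} and (\ref{sig}) yield
\[
\mathcal H_k+|\Sigma_k-a(X'_k)|^2\le C\Big\{(|D_k|^2+h)\big(\rho_k+\varpi(|D_k|)\big)^2+h\ep^2+h\lambda^2|e_k|^2\Big\}.
\]

By Lemma \ref{l6}, (\ref{mod}) and [H1], $\|\varpi(|D_k|)\|_4\le C\ep$. Also $h\lambda^2=\lambda_0^2\ep^2$. By the Cauchy--Schwarz inequality, the expectation of the right-hand side is therefore at most $CNh\ep^2$ for $k\ge k_0$. For $k<k_0$ it is at most $CNh$, since $\rho_k\le C$.

Since $\F_k=\sigma(X'_0,\dots,X'_k)$, the chain rule for entropy gives
\[
\KL\big(Q^{n,N}_\theta\circ\TT^{-1}\,\big|\,P^n_\theta\big)=\sum_{k<n}E[\mathcal H_k].
\]
The quantity in the theorem is thus at most $CNh(n\ep^2+k_0)\le CNT\ep^2$.\qed

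\section{Some remarks on the assumptions}

The dimension does not affect the critical index, because the construction uses $a$ only along the path. The function $t\mapsto a(X_t)$ has the regularity of a Brownian path. For regression on an interval, this is the borderline of Brown and Zhang (1998). Subtracting a local affine fit leaves the same regularity with a small constant, and Theorem \ref{t4} and Lemma \ref{l2} need no more. The fit succeeds once $\partial a$ has a modulus of continuity. Theorem \ref{t3} shows that a bound on $\partial a$ alone does not suffice, however small it is, since $u$ in Section \ref{s7} is arbitrary.

The design in Theorem \ref{t2} has a law that depends on $\theta$. It plays the part of the random Fisher information in LAMN, and it carries all the information on the drift.

Ellipticity and observation of all coordinates are used in Proposition \ref{p1} and Lemma \ref{l4}. Our results therefore do not cover degenerate or partially observed diffusions, nor the general It\^o covariates allowed by Uchida and Yoshida (2012). Finally, we do not claim that the rate in Theorem \ref{t1} (ii) is optimal. For $T\to\infty$ it gives equivalence when $nh^{2\beta/(\beta+1)}\to0$, which is more restrictive than the condition in (iii) for a known diffusion matrix.

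\section*{References}
\begin{description}\setlength{\itemsep}{0pt}
\item Bobkov, S. G. (2018). Berry--Esseen bounds and Edgeworth expansions in the central limit theorem for transport distances. {\it Probab. Theory Related Fields} {\bf170}, 229--262.
\item Bogachev, V. I., R\"ockner, M. and Shaposhnikov, S. V. (2016). Distances between transition probabilities of diffusions and applications to nonlinear Fokker--Planck--Kolmogorov equations. {\it J. Funct. Anal.} {\bf271}, 1262--1300.
\item Brown, L. D. and Low, M. G. (1996). Asymptotic equivalence of nonparametric regression and white noise. {\it Ann. Statist.} {\bf24}, 2384--2398.
\item Brown, L. D. and Zhang, C.-H. (1998). Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. {\it Ann. Statist.} {\bf26}, 279--287.
\item Carter, A. V. (2007). Asymptotic approximation of nonparametric regression experiments with unknown variances. {\it Ann. Statist.} {\bf35}, 1644--1673.
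\item Dalalyan, A. and Rei{\ss}, M. (2006). Asymptotic statistical equivalence for scalar ergodic diffusions. {\it Probab. Theory Related Fields} {\bf134}, 248--282.
\item Dalalyan, A. and Rei{\ss}, M. (2007). Asymptotic statistical equivalence for ergodic diffusions: the multidimensional case. {\it Probab. Theory Related Fields} {\bf137}, 25--47.
\item Davie, A. M. (2014). KMT theory applied to approximations of SDE. In {\it Stochastic Analysis and Applications 2014}, 185--201. Springer.
\item Delattre, S. and Hoffmann, M. (2002). Asymptotic equivalence for a null recurrent diffusion. {\it Bernoulli} {\bf8}, 139--174.
\item Dohnal, G. (1987). On estimating the diffusion coefficient. {\it J. Appl. Probab.} {\bf24}, 105--114.
\item Florens-Zmirou, D. (1993). On estimating the diffusion coefficient from discrete observations. {\it J. Appl. Probab.} {\bf30}, 790--804.
\item Fukasawa, M. and Ogihara, T. (2024). Malliavin calculus techniques for local asymptotic mixed normality and their application to hypoelliptic diffusions. {\it Bernoulli} {\bf30}, 983--1006.
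\item Genon-Catalot, V. and Jacod, J. (1993). On the estimation of the diffusion coefficient for multi-dimensional diffusion processes. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf29}, 119--151.
\item Genon-Catalot, V. and Lar\'edo, C. (2014). Asymptotic equivalence of nonparametric diffusion and Euler scheme experiments. {\it Ann. Statist.} {\bf42}, 1145--1165.
\item Gobet, E. (2001). Local asymptotic mixed normality property for elliptic diffusion: a Malliavin calculus approach. {\it Bernoulli} {\bf7}, 899--912.
\item Grama, I. and Nussbaum, M. (1998). Asymptotic equivalence for nonparametric generalized linear models. {\it Probab. Theory Related Fields} {\bf111}, 167--214.
\item Hoffmann, M. (1999). $L_p$ estimation of the diffusion coefficient. {\it Bernoulli} {\bf5}, 447--481.
\item Jacod, J. (2000). Non-parametric kernel estimation of the coefficient of a diffusion. {\it Scand. J. Statist.} {\bf27}, 83--96.
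\item Koml\'os, J., Major, P. and Tusn\'ady, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. {\it Z. Wahrsch. Verw. Gebiete} {\bf32}, 111--131.
\item Kulik, A. and Scheutzow, M. (2020). Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach. {\it Ann. Probab.} {\bf48}, 3041--3076.
\item Le Cam, L. (1986). {\it Asymptotic Methods in Statistical Decision Theory}. Springer.
\item Mariucci, E. (2016). Asymptotic equivalence of discretely observed diffusion processes and their Euler scheme: small variance case. {\it Stat. Inference Stoch. Process.} {\bf19}, 71--91.
\item Milstein, G. and Nussbaum, M. (1998). Diffusion approximation for nonparametric autoregression. {\it Probab. Theory Related Fields} {\bf112}, 535--543.
\item Norris, J. (1986). Simplified Malliavin calculus. In {\it S\'eminaire de Probabilit\'es XX}, 101--130. Springer.
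\item Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. {\it Ann. Statist.} {\bf24}, 2399--2430.
\item Rei{\ss}, M. (2008). Asymptotic equivalence for nonparametric regression with multivariate and random design. {\it Ann. Statist.} {\bf36}, 1957--1982.
\item Rei{\ss}, M. (2011). Asymptotic equivalence for inference on the volatility from noisy observations. {\it Ann. Statist.} {\bf39}, 772--802.
\item Stroock, D. W. and Varadhan, S. R. S. (1979). {\it Multidimensional Diffusion Processes}. Springer.
\item Trevisan, D. (2016). Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients. {\it Electron. J. Probab.} {\bf21}, no. 22.
\item Uchida, M. and Yoshida, N. (2012). Nondegeneracy of random field and estimation of diffusion. arXiv:1212.5715.
\item Wang, Y. (2002). Asymptotic nonequivalence of GARCH models and diffusions. {\it Ann. Statist.} {\bf30}, 754--783.
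\item Yoshida, N. (2011). Polynomial type large deviation inequalities and quasi-likelihood analysis for stochastic differential equations. {\it Ann. Inst. Statist. Math.} {\bf63}, 431--479.
\item Yoshida, N. (2021). Simplified quasi-likelihood analysis for a locally asymptotically quadratic random field. arXiv:2102.12460.
\end{description}

\end{document}
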